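# Macdonald polynomials and the cohomology of wild character varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper determines the mixed Hodge polynomials of wild character varieties, the spaces of Stokes data of meromorphic connections, when the irregular poles have regular semisimple leading terms. The answer, conjectured by T. Hausel, M. Mereb and M. L. Wong [HMW], is a formula in the modified Macdonald polynomials. As an application we prove the $P=W$ conjecture for the corresponding irregular Hitchin systems.

Write
$$\widetilde J_\lambda(x;q,t)=J_\lambda\Big(\frac{x}{1-t};q,t\Big)=\sum_\mu B_{\lambda,\mu}(q,t)\,m_\mu(x),\qquad \widetilde H_\lambda(x;q,t)=t^{n(\lambda)}\widetilde J_\lambda(x;q,t^{-1}).\tag{1}$$
A. N. Kirillov and M. Noumi [KN] used raising operators to show that these double multinomial coefficients $B_{\lambda,\mu}$ lie in $\mathbb Z[q,t]$, and M. Haiman [Ha] proved their positivity. They are the local factors of the following series in $k$ alphabets:
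$$\Omega_{g,k,r}=\sum_\lambda\ \prod_{s\in\lambda}\frac{(z^{2a}w^{2l})^r\,(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\ \prod_{i=1}^k\widetilde H_\lambda(\mathbf x_i;z^2,w^2).\tag{2}$$
Here $a$ and $l$ are the arm and leg of $s$. For a $k$-tuple $\mu=(\mu^i)$ of partitions of $n$, set
$$\mathbb H_{\mu,r}(z,w)=(z^2-1)(1-w^2)\,\big\langle\operatorname{Log}\Omega_{g,k,r},\ h_{\mu^1}(\mathbf x_1)\cdots h_{\mu^k}(\mathbf x_k)\big\rangle.\tag{3}$$

Let $G=GL_n(\mathbb C)$, with Borel subgroup $B=TU$ and opposite unipotent subgroup $U^-$. Fix $g\ge0$, $k\ge1$, Poincaré ranks $r_1,\dots,r_k\ge0$ with sum $r$, and matrices $a_i=\operatorname{diag}(a_{i1},\dots,a_{in})$. We assume that $a$ is *generic*: $\prod a_{ij}=1$, and no product of $m$ entries from each $a_i$ equals $1$ when $0<m<n$.

If $r_i=0$, let $L_i$ be the centralizer of $a_i$ and let $\mu^i$ list its eigenvalue multiplicities. If $r_i>0$, let $L_i=T$ and $\mu^i=(1^n)$. The *wild character variety* $M$ is the quotient by $G\times\prod L_i$ of the variety of solutions of
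$$\prod_{j=1}^g[A_j,B_j]\ \prod_{i=1}^k C_i\,S^-_{i1}S^+_{i1}\cdots S^-_{ir_i}S^+_{ir_i}\,a_i\,C_i^{-1}=1,\tag{4}$$
where $A_j,B_j,C_i\in G$, $S^+_{ij}\in U$ and $S^-_{ij}\in U^-$. If nonempty, it is smooth and affine ([Bo], [HMW]), of dimension
$$d=(2g-2+k)n^2-\sum_{i,j}(\mu^i_j)^2+r(n^2-n)+2 .$$

**Theorem 1.** *The cohomology of $M$ is of Hodge–Tate type, and*
$$\sum_{j,m}\dim\operatorname{Gr}^W_{2m}H^j(M)\,q^mt^j=(qt^2)^{d/2}\ \mathbb H_{\mu,r}\Big(q^{1/2},\,-\frac1{tq^{1/2}}\Big).\tag{5}$$

(See Theorem 3.1.) By Poincaré duality, this is the conjecture of [HMW].

The irregular poles are handled by a comparison theorem. Replace each pole with $r_i>0$ by $r_i+1$ ordinary punctures. One carries an invariant full flag with eigenvalues $a_{i1},\dots,a_{in}$, and the others carry arbitrary unipotent monodromy. Let $\overline M$ be the resulting character variety, which is singular in general.

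**Theorem 2.** *There is a natural morphism $M\to\overline M$ that induces an isomorphism on rational cohomology.*

(See Theorem 4.2.)

**Theorem 3.** *Suppose that $\mu^i=(1^n)$ for all $i$. Under the wild nonabelian Hodge correspondence, the perverse filtration of the irregular Hitchin map satisfies $P_m=W_{2m}=W_{2m+1}$.*

(See Theorem 8.1.)

Formula (5) was proved at $t=-1$ in [HMW]. Its case $r=0$ was conjectured in [HR1] and [HLR]. For that case, the specialization $q=1$ is due to A. Mellit [Me], following O. Schiffmann [Sc], and the pure part for $\mu=((n))$ was found in [SV]. Our concern is $r>0$. We need the tame case together with the action of a product of symmetric groups, and we prove it here in that form. For the $P=W$ theorem without irregular poles, see [MS] and [HMMS]. With irregular poles it was known in special cases, such as the Painlevé surfaces [Sz]. Generators of the pure part of the cohomology of the irregular Higgs moduli spaces were given in [LL].

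Several ideas come from earlier work. Stable pairs were proposed as a route to such formulas in [CDDP], on physical grounds. The link between Hilbert schemes of curves and the perverse filtration is due to [MY] and [MiS], and the raising and lowering operators of Section 5 are J. Rennemo's [Re]. The passage from Higgs bundles to nilpotent endomorphisms follows [HLR], [Sc] and [Me]. Mellit also recognized Macdonald polynomials, in a different local count, by calculating on $\mathbb P^1$. The relation between the unipotent cone and the full twist, which underlies Theorem 2, goes back to N. Kawanaka [Ka] and is studied in [BT] and [Tr].

Sections 1 and 2 contain preliminaries. Section 3 reduces Theorem 1 to two lemmas. The first is proved in Section 4 and the second in Sections 5–7, where $P_\lambda(x/(1-u);qu,u)$ is shown to count chains of lattices over $\mathbb F_q$. Section 8 treats $P=W$.

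*Notes*: Ramified poles, and irregular poles whose leading term has a repeated eigenvalue, are not covered. Nonabelian Hodge theory is used only in Section 8. Cohomology has rational coefficients unless another choice is indicated.

### Contents

§1: Macdonald's operator and the Cauchy kernel.
§2: Tautological classes in the tame case.
§3: Mixed Hodge polynomials.
§4: Stokes factors and the unipotent cone.
§5: Raising operators on Hilbert schemes of spectral curves.
§6: Counting Higgs bundles with a section.
§7: Chains of lattices and Macdonald polynomials.
§8: The wild $P=W$ theorem.
References

## §1: Macdonald's operator and the Cauchy kernel

We collect the facts on symmetric functions that will be needed; see [Ma], Chapter VI, and [GHT].

Let $\psi_d$ raise all variables and parameters to the $d$-th power. Put $\operatorname{Exp}=\exp\sum_d\psi_d/d$ and $\operatorname{Log}=\sum_d\frac{\text{möb}(d)}d\psi_d\log$, where möb is the Möbius function. One has
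$$\widetilde J_\lambda(x;0,0)=s_\lambda,\qquad \widetilde H_\lambda(1,0,0,\dots)=1,\qquad\langle\widetilde H_\lambda,e_{|\lambda|}\rangle=q^{n(\lambda')}t^{n(\lambda)}.\tag{1.1}$$
With $c=(q-1)(1-t)$, the Cauchy identity is
$$\Pi(x,y):=\operatorname{Exp}\frac{p_1(x)p_1(y)}c=\sum_\lambda\frac{\widetilde H_\lambda(x)\widetilde H_\lambda(y)}{\prod_{s\in\lambda}(q^{a+1}-t^l)(q^a-t^{l+1})}.\tag{1.2}$$
Let $\mathsf Df$ be the constant term in $v$ of $f[x-c/v]\sum_j(-v)^je_j(x)$, where the brackets denote plethystic substitution. This form of Macdonald's operator satisfies
$$\mathsf D\widetilde H_\lambda=\Big(1+c\sum_{(i,j)\in\lambda}q^{j-1}t^{i-1}\Big)\widetilde H_\lambda,\qquad \mathsf D_x\Pi=\Pi\sum_{j\ge0}e_j(x)e_j(y).\tag{1.3}$$
The second formula follows directly from the definitions.

We shall substitute $(qu,u^{-1})$ for $(q,t)$, with $q$ a prime power and $u$ an indeterminate. The eigenvalues remain distinct, because they determine the length of each diagonal of $\lambda$.

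## §2: Tautological classes in the tame case

Here we describe the weight filtration, in the absence of irregular poles, in terms of characteristic classes.

Let $X$ be a smooth projective curve of genus $g$ with distinct points $p_1,\dots,p_k$. Put $D=\sum p_i$ and
$$\kappa=(g-1)n^2+1+\tbinom n2\deg D.\tag{2.1}$$
A family $E$ of rank $n$ bundles on $X$, with full flags at the $p_i$, has *tautological classes*
$$\tau_j(\gamma)=\int_X\gamma\operatorname{ch}_j(E)\quad(j\ge1,\ \gamma\in H^*(X)),\qquad\eta_{ij}=c_1(\operatorname{gr}_jE_{p_i}).\tag{2.2}$$
We assign *level* $j$ to $\tau_j(\gamma)$ and level $1$ to $\eta_{ij}$. Let $\mathcal A$ be the free graded commutative algebra on these symbols, linear in $\gamma$, with the constant $\tau_1(1)$ omitted. It is filtered by total level, and $\mathfrak S_n^k$ acts on it by permuting the $\eta_{ij}$.

Fix $e$ prime to $n$. For $(\hbar,\xi)\in\mathbb C\times\mathbb C^{nk}$ with $\hbar e+\sum\xi_{ij}=0$, consider slope stable logarithmic $\hbar$-connections of rank $n$ and degree $e$, with residue-invariant full flags on which the eigenvalues are the $\xi_{ij}$. Denote their stack by $\mathcal D(\hbar,\xi)$.

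Call $\xi$ *generic* if $\sum\xi_{ij}=0$, the entries of each $\xi_i$ are distinct, and no sum of $m$ entries from each $\xi_i$ vanishes for $0<m<n$.

**Proposition 2.1.** *The map $\mathcal A\to H^*(\mathcal D(\hbar,\xi))$ is surjective. Its kernel $\mathcal I$ is independent of $(\hbar,\xi)$ and stable under $\mathfrak S_n^k$.*

*Proof.* These stacks form a family over a vector space. Its coarse space $\mathfrak D$ is projective over Simpson's moduli space [Si].

The family is smooth. By stability and Serre duality the obstruction is detected by the trace, and the determinant is unobstructed because $\hbar e+\sum\xi_{ij}=0$ (see [In]). The scaling action has limits at zero, by semistable reduction [La]. Its fixed locus is projective, since it lies in the zero fibre of the proper Hitchin map. Thus $\mathfrak D$ is semiprojective. By [HR2], §1.3, applied over lines in the base, $H^*(\mathfrak D)$ is pure and restricts isomorphically to every fibre.

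Each stack is the product of its coarse space and $B\mathbb G_m$. A splitting is given by a combination of $\det E_{p_1}$ and $\det R\Gamma(E)$, whose Chern class is tautological.

For $\hbar=0$ and distinct eigenvalues, the tautological classes generate the pure part of the cohomology ([LL], Theorem 1.2 and its stated extension to several poles, after Markman). This proves the first two assertions. For generic $\xi$, reordering eigenlines identifies $\mathcal D(0,\xi)$ with $\mathcal D(0,\sigma\xi)$, which proves the last. ∎

Put $\mathcal R=\mathcal A/\mathcal I$, with level filtration $\mathcal R_{\le m}$. Let $\mathcal B(a)$ be the stack of local systems on $X\setminus D$ with monodromy-invariant full flags on which the eigenvalues are the $a_{ij}$. For generic $a$ all its objects are irreducible, so it is smooth of dimension $2\kappa-1$.

**Proposition 2.2.** *For generic $a$ and suitable $e$, one has $H^*(\mathcal B(a))=\mathcal R$. This cohomology is Hodge–Tate, and $W_{2m}=\mathcal R_{\le m}$.*

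*Proof.* Write $a_{ij}=\exp(-2\pi\sqrt{-1}\,\xi_{ij})$, taking equal logarithms for equal eigenvalues at the same point. Put $e=-\sum\xi_{ij}$.

Let $\delta$ be the greatest common divisor of the eigenvalue multiplicities. A prime dividing both $e$ and $\delta$ would give a subproduct equal to $1$, so $\gcd(e,\delta)=1$. Changing the logarithms alters $e$ by any multiple of $\delta$, so we can make $e$ prime to $n$. Deligne's extension now identifies $\mathcal B(a)$ analytically with $\mathcal D(1,\xi)$.

For the weights we adapt V. Shende's argument [Sh]. Choose small discs $\Delta_i$ around the $p_i$, and triangulate $X$ compatibly. The stack $\mathcal Y_i=[Ua_i/B]$ of flagged local systems on $\partial\Delta_i$ has cohomology $\mathbb Q[\eta_{i1},\dots,\eta_{in}]$. Form a space $\mathcal Y$ by attaching each $\mathcal Y_i\times\Delta_i$ to $BG$ along $\mathcal Y_i\times\partial\Delta_i$. The universal local system defines a map
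$$\mathcal B(a)\times X\longrightarrow\mathcal Y .$$
After framing at the vertices, this is given by a morphism of diagrams of simplicial varieties, in which $X$ enters as a simplicial set. It therefore respects mixed Hodge structures, with $H^*(X)$ of type $(0,0)$ ([De], §8).

The chosen logarithms extend the universal bundle of $BG$ to a topological bundle $V$ on $\mathcal Y$, which pulls back to Deligne's extension. In the exact sequence
$$\bigoplus_iH^{2j-2}(\mathcal Y_i)\to H^{2j}(\mathcal Y)\to H^{2j}(BG)\to0,$$
the outer terms have types $(j-1,j-1)$ and $(j,j)$. Over $\mathbb C$, therefore, $\operatorname{ch}_j(V)$ is the sum of a class in Deligne's component $I^{j,j}$ and a class from the first term.

Consequently $\tau_j(\gamma)\in I^{j,j}$ when $\deg\gamma>0$, and $\tau_j(1)$ lies in $I^{j,j}$ after subtraction of a polynomial of degree $j-1$ in the $\eta$'s. Also $\eta_{ij}\in I^{1,1}$. These corrections preserve the level filtration. The corrected classes generate the cohomology and Deligne's splitting is multiplicative, so the proposition follows. ∎

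## §3: Mixed Hodge polynomials

We now state the main result and reduce it to two lemmas. Write $WH(M;q,t)$ for the left side of (5).

**Theorem 3.1.** *The cohomology of $M$ is Hodge–Tate, and*
$$WH\big(M;z^2,-1/(zw)\big)=w^{-d}\,\mathbb H_{\mu,r}(z,w).\tag{3.1}$$

**Corollary.** *One has $\mathbb H_{\mu,r}(-z,w)\in\mathbb N[z,w]$.*

Indeed, a class of degree $j$ and weight $2m$ contributes $z^{2m-j}w^{d-j}$. Both exponents are nonnegative, because $M$ is smooth and affine.

Let $\mathcal M$ be the quotient stack defined by (4). Only scalars have fixed points, so $H^*(\mathcal M)=H^*(M)\otimes H^*(B\mathbb G_m)$ as mixed Hodge structures. Define $\mathcal M^{\rm fl}$ by replacing the conjugacy class at each tame point by a flagged monodromy as in Section 2, with equal eigenvalues adjacent. Let $a^+$ be obtained from $a$ by appending $r$ identity matrices. It is again generic.

**Lemma 3.2.** *The stack $\mathcal M^{\rm fl}$ is open in $\mathcal B(a^+)$. Let $\mathcal R=H^*(\mathcal B(a^+))$, and let $\mathfrak S_n^r$ act at the added points. Then restriction is an isomorphism $\mathcal R^{\mathfrak S_n^r}\to H^*(\mathcal M^{\rm fl})$.*

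**Lemma 3.3.** *In the setting of Section 2, suppose that $X$ and the $p_i$ are defined over a number field. If $\sigma\in\mathfrak S_n^k$ has cycle type $\rho$, then*
$$\sum_{j,m}\operatorname{Tr}(\sigma\mid\operatorname{Gr}_m\mathcal R^j)\,z^{2m}(-zw)^{-j}=\operatorname{sgn}(\sigma)\,w^{-2\kappa}\,\frac{(z^2-1)(1-w^2)}{1-w^{-2}}\,\langle\operatorname{Log}\Omega_{g,k,0},p_\rho\rangle.\tag{3.2}$$

*Proof of Theorem 3.1.* The character stacks do not depend on the complex structure of $X$. We may thus use Lemma 3.3 with $k+r$ points. Put $\nu=\sum\binom{\mu^i_j}2$, so that $d=2\kappa-2\nu$. Let $\mathfrak S_\mu$ be the Young subgroup of type $\mu$, and let $\Delta$ be the product of the differences $\eta_{ij}-\eta_{ij'}$, $j<j'$, within its blocks.

Let $\iota:\mathcal F\to\mathcal M^{\rm fl}$ be the locus where each tame monodromy is scalar on the blocks of its flag. This is the zero locus of a section of a rank $\nu$ bundle with Euler class $\pm\Delta$. It is also a bundle $\pi:\mathcal F\to\mathcal M$ of products of flag varieties of dimension $\nu$. Hence it is smooth of codimension $\nu$, and
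$$\iota_*1=\pm\Delta,\qquad \pi_*\iota^*\iota_*\pi^*=\pm|\mathfrak S_\mu| .$$
So $\iota_*\pi^*$ is injective and $\pi_*\iota^*$ is surjective.

On tautological classes, $\pi_*\iota^*$ is antisymmetrization followed by division by $\pm\Delta$. By Lemma 3.2, $H^*(\mathcal M)$ is therefore spanned by the images of the elements $f\in\mathcal A^{\mathfrak S_\mu\times\mathfrak S_n^r}$. For these, $\iota_*\pi^*f=\pm\Delta f$. It follows that $\iota_*\pi^*$ identifies $H^{*-2\nu}(\mathcal M)(-\nu)$ with the part of $\mathcal R$ that is antisymmetric under $\mathfrak S_\mu$ and symmetric under $\mathfrak S_n^r$. By Proposition 2.2, this part is Hodge–Tate and its weights are twice the levels.

Average (3.2) against this character and cancel the factor $1/(1-w^{-2})$ contributed by $B\mathbb G_m$. We obtain
$$WH\big(M;z^2,-1/(zw)\big)=w^{-d}(z^2-1)(1-w^2)\,\langle\operatorname{Log}\Omega_{g,k+r,0},\ h_\mu\otimes e_n^{\otimes r}\rangle .$$
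If $r>0$, some $h_{\mu^i}$ equals $p_1^n$, so $\operatorname{Log}$ can be replaced by $\log$, both here and in (3). Pairing with $\sum_me_m$ is a ring homomorphism. By (1.1), applying it in the last $r$ alphabets turns $\Omega_{g,k+r,0}$ into $\Omega_{g,k,r}$. ∎

For example, $g=0$, $k=1$, $n=2$, $r=3$ gives the Painlevé II surface. With $q=z^2$ and $t=w^2$, formula (3) becomes
$$\frac{q^3}{(q-1)(q-t)}+\frac{t^3}{(t-1)(t-q)}+\frac1{(1-q)(1-t)}=q+t+1 .$$
Hence $WH=1+qt^2+q^2t^2$ in the variables of (5).

## §4: Stokes factors and the unipotent cone

This section proves Theorem 2 and Lemma 3.2. We may assume $n\ge2$.

Let $\mathcal U\subset G$ be the unipotent cone, and let $\pi:\widetilde{\mathcal U}=\{(B',v):v\in B'\cap\mathcal U\}\to\mathcal U$ be the Springer resolution. The cone is a rational homology manifold, and the trace $R\pi_*\mathbb Q\to\mathbb Q_{\mathcal U}$ is the projection onto a direct summand [BM]. Let $\mathcal U^\circ\cong U\times U^-$ be the open subset of $\widetilde{\mathcal U}$ where $B'$ is opposite to $B$, and let $\pi^\circ$ be the restriction of $\pi$. Define
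$$K=\operatorname{Cone}\big(R\pi^\circ_!\mathbb Q\to R\pi_*\mathbb Q\to\mathbb Q_{\mathcal U}\big),\tag{4.1}$$
the cone being that of the composite.

**Lemma 4.1.** *Let $F$ be a constructible complex on $G$, equivariant under conjugation by $B$ and right translation by $U$. Then $H_c^*(\mathcal U,K\otimes F)=0$.*

*Proof.* Identify $\mathcal U$ with the nilpotent cone $\mathcal N\subset\mathfrak g$ by $v=1+Z$. We first prove the additive analogue and then degenerate to it.

*Step 1. The direct image of $K$ with compact supports along $\mathfrak g\to\mathfrak g/\mathfrak n$ is zero.*

Since $K$ is conic, this means that its Fourier–Sato transform vanishes on $\mathfrak b=\mathfrak n^\perp$. Up to a shift, the transform carries the constant sheaf on the bundle $\{Z\in\mathfrak n'\}$ to that on $\{A\in\mathfrak b'\}$. This holds both over the flag variety and over its open cell. By Springer theory, the summand $\mathbb Q_{\mathcal N}$ goes to the sign summand of the Grothendieck sheaf.

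Let $\mathrm{Fl}_A$ be the variety of $A$-stable flags, and $\mathrm{Fl}^\circ_A$ its intersection with the open cell. The stalk of the transform at $A$ is, up to a shift, the cone of the composite
$$H_c^*(\mathrm{Fl}_A^\circ)\to H^*(\mathrm{Fl}_A)\to H^*(\mathrm{Fl}_A)^{\rm sgn}.\tag{4.2}$$

Let $A\in\mathfrak b$. If $A$ is not semisimple, the first term vanishes, because opposite Borel subalgebras meet in a Cartan subalgebra. The last term also vanishes, since the sign representation occurs only when the nilpotent part of $A$ is zero.

If $A$ is semisimple, conjugate it by $U$ into $\mathfrak t$. Then $\mathrm{Fl}_A$ is a disjoint union of flag varieties of its centralizer $L$, and $\mathrm{Fl}^\circ_A$ is the open cell of one component. The first term of (4.2) is the line spanned by the top class of that component. The top classes of the components span $\operatorname{Ind}_{W_L}^{\mathfrak S_n}\operatorname{sgn}$, and each of them projects onto the one-dimensional sign part of $H^*(\mathrm{Fl}_A)$. So (4.2) is an isomorphism.

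*Step 2. Degeneration.*

Extend $F$ by zero to all matrices. Consider the family $F_s(Z)=F(1+sZ)$ for $s\ne0$, and let $\Psi$ be its complex of nearby cycles at $s=0$. This is the Verdier specialization of $F$ at $1$.

The family is invariant under the automorphisms $Z\mapsto Z+Y+sZY$ with $Y\in\mathfrak n$. Nearby cycles commute with smooth pullback, so $\Psi$ is pulled back from $\mathfrak g/\mathfrak n$. Step 1 and the projection formula give
$$H_c^*(\mathcal N,K\otimes\Psi)=0.\tag{4.3}$$
For a conic complex $K'$ on $\mathcal N$, the base change maps for nearby cycles give a natural map
$$H_c^*(\mathcal N,K'\otimes\Psi)\longrightarrow H_c^*(\mathcal N,K'\otimes F_s)=H_c^*(\mathcal U,K'\otimes F).\tag{4.4}$$
It remains to show that this is an isomorphism for $K'=K$.

For $\sigma\in\mathfrak S_n$, let $K_\sigma$ be the direct image with compact supports of the constant sheaf on the part of $\widetilde{\mathcal U}$ over the Bruhat cell $U\sigma B/B$. The complex $R\pi^\circ_!\mathbb Q$ is one of the $K_\sigma$, and $\mathbb Q_{\mathcal N}$ is a summand of an iterated extension of them. So it suffices to treat $K'=K_\sigma$.

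By equivariance under conjugation by $U$, the map (4.4) is then a shift of
$$H_c^*(\sigma\mathfrak n,\Psi)\to H_c^*(\sigma\mathfrak n,F_s).$$
These groups are the stalks at $0$ of the hyperbolic restrictions along $\mathfrak g\leftarrow\sigma\mathfrak b\to\mathfrak t$. Hyperbolic restriction of $\mathbb G_m$-equivariant complexes commutes with nearby cycles [Ri]. Hence the restriction of $\Psi$ is the specialization at $0\in\mathfrak t$ of the restriction of $F_1$. Specialization preserves the stalk at the origin [Ve], so the map is an isomorphism. ∎

We next rewrite the Stokes data at one pole, dropping the index $i$. Given $z_1\in U$, put
$$z_{j+1}=z_jS_j^+,\qquad v_j=z_jS_j^-z_j^{-1},\qquad b=z_{r+1}az_1^{-1}\in Ua .$$
Then
$$z_1\,S_1^-S_1^+\cdots S_r^-S_r^+\,a\,z_1^{-1}=v_1\cdots v_r\,b.\tag{4.5}$$
The pair $(z_j,S_j^-)$ is a point of $\mathcal U^\circ$ over $v_j$. We obtain an isomorphism
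$$G\times_T(U^-\times U)^r\cong G\times_B\big((\mathcal U^\circ)^r\times Ua\big),\tag{4.6}$$
compatible with the monodromy maps to $G$.

Make this substitution in (4) at every irregular pole. Enlarging each $\mathcal U^\circ$ to $\widetilde{\mathcal U}$ gives the open embedding $\mathcal M^{\rm fl}\subset\mathcal B(a^+)$. Projecting each $\mathcal U^\circ$ to $\mathcal U$ gives morphisms $\mathcal M\to\overline{\mathcal M}$ and $\mathcal M^{\rm fl}\to\overline{\mathcal M}{}^{\rm fl}$. The coarse space of $\overline{\mathcal M}$ is $\overline M$.

**Theorem 4.2.** *These two morphisms induce isomorphisms on cohomology, and so does $M\to\overline M$.*

*Proof.* The argument is the same for both morphisms. Let $V^\circ\to\overline V$ be the map of solution varieties, before dividing by $G$ and the copies of $B$ in (4.6).

Change the factors from $\mathcal U^\circ$ to $\mathcal U$ one at a time. At the step concerning $v_j$, let $V'$ be the solution variety in which $v_j$ is allowed to be any element of $G$, and put $F=R(v_j)_!\mathbb Q_{V'}$. This complex is equivariant under conjugation by $B$. It is also equivariant under right translation by $y\in U$, because the substitution
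$$v_j\mapsto v_jy,\qquad v_{j'}\mapsto y^{-1}v_{j'}y\quad(j'>j),\qquad b\mapsto y^{-1}b$$
preserves (4.5) and lifts to the remaining factors $\mathcal U^\circ$. By Lemma 4.1, each step is an isomorphism on $H_c^*$. Thus the trace $H_c^*(V^\circ)\to H_c^*(\overline V)$ is an isomorphism.

The representations in $\overline V$ are irreducible, so the map $\overline V\to[\mathcal U/G]^r$ is smooth. Hence $\overline V$ is a rational homology manifold, and the trace is Poincaré dual to the pullback $H^*(\overline V)\to H^*(V^\circ)$. This pullback is therefore an isomorphism, and the same holds in equivariant cohomology. Removing the common factor $H^*(B\mathbb G_m)$ gives the last assertion. ∎

*Proof of Lemma 3.2.* We must identify $H^*(\overline{\mathcal M}{}^{\rm fl})$ with $\mathcal R^{\mathfrak S_n^r}$. The map $\mathcal B(a^+)\to\overline{\mathcal M}{}^{\rm fl}$ is a smooth base change of a product of Springer resolutions. So pullback embeds $H^*(\overline{\mathcal M}{}^{\rm fl})$ in $\mathcal R$, and the trace is a retraction, linear over this subring.

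The subring contains $\mathcal R^{\mathfrak S_n^r}$, because Deligne's extension does not involve the added flags. As a module over $\mathcal R^{\mathfrak S_n^r}$, the ring $\mathcal R$ is generated by monomials in the added $\eta$'s. Their traces come from $H^*([\mathcal U/G]^r)=H^*(BG^r)$, so they are symmetric polynomials. The image of the retraction is thus $\mathcal R^{\mathfrak S_n^r}$. ∎

## §5: Raising operators on Hilbert schemes of spectral curves

Our aim here is to realize each step of the level filtration as the cohomology of a variety. For use in Section 8 we allow $D=\sum(r_i+1)p_i$, and define $\kappa$ by (2.1).

At each $p_i$ fix polar parts $\xi_{i1},\dots,\xi_{in}$ of one-forms, of order at most $r_i+1$, with distinct coefficients in that order. Assume that the residues have total sum zero, and that no sum of $m$ residues from each point vanishes for $0<m<n$.

Let $A$ be the affine space of degree $n$ spectral curves in $\operatorname{Tot}K_X(D)$ whose branches have these polar parts. Such a curve is étale over the $p_i$. It is integral, by the residue theorem applied to a component, and it has arithmetic genus $\kappa$. If $A$ is nonempty, then $\dim A=\kappa$ by Riemann–Roch. The points over $p_i$ give sections $c_{ij}$ through the smooth locus.

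Let $\mathcal D$ be the smooth stack of Higgs bundles of degree $e$ with spectral curve in $A$ (see [LL], §2). Its objects are the torsion-free sheaves of rank one on these curves [BNR]. In the tame case $\mathcal D=\mathcal D(0,\xi)$.

Let $Y_m$ be the relative Hilbert scheme of $m$ points on the curves. The ideal sheaf of the universal subscheme, pushed forward to $X$, gives it tautological classes.

Take $N$ large, in the residue class modulo $n$ for which this bundle has degree $e$ after a twist by a multiple of $p_1$. Such a twist preserves the level filtration. The Abel map then makes $Y_N$ the complement of the zero section in a vector bundle of rank $N+1-\kappa$ over $\mathcal D$. It is a projective bundle over the coarse space. Thus $Y_N$ is smooth, and $H^*(\mathcal D)\to H^*(Y_N)$ is surjective, and bijective in degrees $\le2(N-\kappa)$.

Adding distinct smooth points away from a given subscheme identifies $Y_m\times\mathbb A^{N-m}$ étale locally with $Y_N$. Hence every $Y_m$ is smooth, of dimension $\kappa+m$.

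The nested Hilbert scheme has projections $p_-:Y_{m,m+1}\to Y_m$ and $p_+:Y_{m,m+1}\to Y_{m+1}$. Adding the point $c_{11}$ gives an embedding $\iota:Y_m\to Y_{m+1}$. Define the raising and lowering operators
$$L^+v=p_{+*}\big([Y_{m,m+1}]\cap p_-^*v\big),\qquad L^-=\iota^*.\tag{5.1}$$
Both preserve cohomological degree.

**Theorem 5.1.** *Suppose that $H^*(\mathcal D)$ is generated by tautological classes. For $N\gg m$, the operator $(L^+)^{N-m}$ identifies $H^*(Y_m)$ with the part of $H^*(\mathcal D)$ of level at most $m$.*

*Proof.* Let $S$ be the blow-up of the projective completion of $\operatorname{Tot}K_X(D)$ at the $nk$ points $c_{ij}$. The curves lift to $S$, which gives maps $f_m:Y_m\to S^{[m]}$.

*Step 1. The commutation relation.*

The scheme $Y_{m,m+1}$ is the fibre product of $Y_{m+1}$ with the smooth variety $S^{[m,m+1]}$ over $S^{[m+1]}$. Its components therefore have dimension at least $\kappa+m+1$.

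Subschemes of length $j$ supported at a given point of a surface form a family of dimension $j-1$, and so do nested pairs of lengths $j-1,j$ [ES]. Hence the locus where the larger subscheme meets a singular point of the curve has dimension at most $\kappa+m$. So $Y_{m,m+1}$ is irreducible, generically smooth and of the expected dimension. Base change gives
$$f_{m+1}^*\,\mathfrak a=L^+f_m^*,\tag{5.2}$$
where $\mathfrak a$ is the operator defined by $S^{[m,m+1]}$.

The divisor $p_+^{-1}(\iota Y_m)$ has the components $\{Z\subset Z+c_{11}\}\cong Y_m$ and $\{Z+c_{11}\subset Z'+c_{11}\}\cong Y_{m-1,m}$. Each has multiplicity one, since $p_+$ is étale over reduced subschemes of the smooth locus. This gives Rennemo's relation
$$L^-L^+-L^+L^-=1.\tag{5.3}$$
As $L^-$ is locally nilpotent, $\bigoplus_mH^*(Y_m)=\mathbb Q[L^+]\otimes\ker L^-$. So $L^+$ is injective and $L^-$ is surjective.

*Step 2. Tautological classes.*

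For $\alpha\in H^*(S)$, let $G_j(\alpha)\in H^*(S^{[m]})$ be the component of degree $\deg\alpha+2j-2$ of $\int_S\operatorname{ch}(\mathcal O_Z)\operatorname{td}(S)\,\alpha$. Its pullback to $Y_m$ depends only on the restriction of $\alpha$ to the complement of the section at infinity. The cohomology of that complement is spanned by $H^*(X)$ and the exceptional classes $\epsilon_{ij}$. Grothendieck–Riemann–Roch gives
$$f_m^*G_j(\gamma)=-\tau_j(\gamma)+(\text{lower level}),\qquad f_m^*G_j(\epsilon_{ii'})=-\eta_{ii'}^{\,j}/j!\,.\tag{5.4}$$
The operator $L^-$ fixes the $\eta$'s and replaces $\operatorname{ch}E$ by $\operatorname{ch}E-[p_1]\exp\eta_{11}$. Since it is surjective, tautological generation descends from $Y_N$ to every $Y_m$. By (5.4), $f_m^*$ is surjective.

*Step 3. The image of the raising operator.*

The space $\bigoplus_mH^*(S^{[m]})$ is generated from the vacuum by Nakajima's supercommuting creation operators $\mathfrak a_j(\alpha)$, with $\mathfrak a=\mathfrak a_1(1)$. The $j$-fold commutator of multiplication by $G_j(\alpha)$ with $\mathfrak a$ equals $\pm\mathfrak a_j(\alpha)$ ([LQW], Theorem 2.1(v)). So, for $v\in H^*(S^{[m]})$ and $m+j\le N$,
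$$G_j(\alpha)\,\mathfrak a^{N-m}v\equiv\pm\tbinom{N-m}j\,\mathfrak a^{N-m-j}\mathfrak a_j(\alpha)v\pmod{\mathfrak a^{N-m-j+1}H^*(S^{[m+j-1]})}.$$
By induction on $m$, the space $\mathfrak a^{N-m}H^*(S^{[m]})$ is the span of the products $\prod_sG_{j_s}(\alpha_s)$ with $\sum j_s\le m$.

Apply $f_N^*$. By (5.2) and Step 2, $(L^+)^{N-m}H^*(Y_m)$ is the part of $H^*(Y_N)$ of level at most $m$. This part lies in degrees at most $2m$, where $H^*(Y_N)=H^*(\mathcal D)$. ∎

## §6: Counting Higgs bundles with a section

We return to the tame case and express the point count of $Y_m$ through nilpotent endomorphisms.

In this section and the next, $X$ and the $p_i$ are defined over a finite field $\mathbb F_q$ of large characteristic. Let $\xi$ be generic with entries in $\overline{\mathbb F}_q$, and suppose that Frobenius permutes them by $\sigma\in\mathfrak S_n^k$, of cycle type $\rho$. Then $Y_m$ is defined over $\mathbb F_q$.

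For a nilpotent matrix $\theta$, let $\Phi_\theta(x)$ be the sum of $\prod_jx_j^{\dim\operatorname{gr}_j}$ over all $\theta$-stable flags. It is symmetric, and the numbers $\langle\Phi_\theta,p_\rho\rangle$ are the values of the Green polynomials ([Ma], III.7).

Call a bundle *admissible* if its smallest Harder–Narasimhan slope is at least $-n(2g+k)$. For $\varepsilon=0,1$, put
$$Z^\varepsilon=\sum_{(E,\theta)}\frac{|H^0(E)|^\varepsilon\,u^{\chi(E)}}{|\operatorname{Aut}(E,\theta)|}\prod_{i=1}^k\Phi_{\theta(p_i)}(\mathbf x_i).\tag{6.1}$$
The sum is over admissible bundles of all ranks with a nilpotent endomorphism. In each rank it is a Laurent series in $u$. Let $Z_d^\varepsilon$ be the same series over $\mathbb F_{q^d}$, with $u^d$ in place of $u$.

**Proposition 6.1.** *One has*
$$\sum_m|Y_m(\mathbb F_q)|\,u^{m+1-\kappa}=\operatorname{sgn}(\sigma)\,q^\kappa\sum_{d\ge1}\frac{\text{möb}(d)}d\Big\langle\log\frac{Z_d^1}{Z_d^0}(\mathbf x^d),\ p_\rho\Big\rangle.\tag{6.2}$$

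*Proof.* Let $O_i\subset\mathfrak{gl}_n(\mathbb F_q)$ be the orbit with eigenvalues $\xi_i$. Let $S_\varepsilon$ be the sum of $|H^0(E)|^\varepsilon u^{\chi(E)}/|\operatorname{Aut}(E,\phi)|$ over Higgs bundles with $E$ admissible and residues in the $O_i$.

Dualizing ideal sheaves identifies the points of $Y_m$ with Higgs bundles having $\chi=m+1-\kappa$, equipped with a nonzero section. Such a bundle is admissible, since the section and its images under $\phi,\dots,\phi^{n-1}$ generate it generically. Thus the left side of (6.2) is $S_1-S_0$.

By Serre duality, matrices $A_i$ are the residues of a Higgs field on $E$ exactly when $\sum\operatorname{tr}(A_i\theta(p_i))=0$ for all $\theta\in\operatorname{End}E$. There are then $q^{h^1(\mathcal End\,E)}$ such fields. Fix a nontrivial additive character $\mathbf e$, and put $\widehat O_i(\theta)=\sum_{A\in O_i}\mathbf e(\operatorname{tr}A\theta)$. We obtain
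$$S_\varepsilon=q^{(g-1)n^2}\sum_{(E,\theta)}\frac{|H^0(E)|^\varepsilon u^{\chi(E)}}{|\operatorname{Aut}(E,\theta)|}\prod_i\widehat O_i(\theta(p_i)),\tag{6.3}$$
where $E$ is admissible of rank $n$ and $\theta$ is now any endomorphism.

Let $\Xi_i$ be the set of entries of $\xi_i$. The Springer–Kazhdan formula ([Le], Chapter 7) states that
$$\widehat O_i(\theta)=\operatorname{sgn}(\sigma_i)\,q^{\binom n2}\sum_f\mathbf e\Big(\sum_{\xi\in\Xi_i}\xi f(\xi)\Big)\prod_y\langle\Phi_{\theta_y},p_{\rho(f,y)}\rangle.\tag{6.4}$$
Here $f$ runs over the Frobenius-equivariant maps $\Xi_i\to\overline{\mathbb F}_q$, and $y$ over representatives of the Frobenius orbits in $\overline{\mathbb F}_q$. If $y$ has degree $d$, then $\theta_y$ is the nilpotent part of $\theta$ at the eigenvalue $y$, taken over $\mathbb F_{q^d}$. The partition $\rho(f,y)$ is the cycle type of the $d$-th power of Frobenius on $f^{-1}(y)$.

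A global endomorphism has constant eigenvalues. Its primary component at $y$ is equivalent to a nilpotent pair on $X\otimes\mathbb F_{q^d}$. So, with $\Xi=\bigsqcup\Xi_i$,
$$S_\varepsilon=\operatorname{sgn}(\sigma)\,q^{\kappa-1}\sum_{f:\,\Xi\to\overline{\mathbb F}_q}\mathbf e\Big(\sum_{\xi\in\Xi}\xi f(\xi)\Big)\prod_y\langle Z^\varepsilon_{\deg y},p_{\rho(f,y)}\rangle .$$
Expand each $Z_d^\varepsilon$ as $\exp\log Z_d^\varepsilon$. The sum over $f$ becomes a sum, over the partitions of $\Xi$ into Frobenius-stable blocks $I$, of the products of the quantities
$$c(I)=\sum_d\frac1d\,\langle\log Z_d^\varepsilon,p_{\rho(I)/d}\rangle\sum_{s:\,I\to\mathbb Z/d}\ \sum_{\deg y=d}\mathbf e\Big(\sum_{\xi\in I}\xi\,y^{q^{s(\xi)}}\Big).$$
In this formula $\rho(I)$ is the cycle type on $I$, the integer $d$ divides all its parts, $s$ is equivariant, and $y$ runs over all elements of degree $d$.

The pairing vanishes unless $I$ meets every $\Xi_i$ in the same number of elements. By Möbius inversion, the innermost sum is $\sum\text{möb}(d/d')\,q^{d'}$, taken over those $d'\mid d$ for which
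$$\sum_{\xi\in I,\ s(\xi)\equiv0\bmod d'}\xi=0 .$$
By genericity this happens only when $I=\Xi$ and $d'=1$. Hence only the partition with one block contributes, and its innermost sum is $q\,\text{möb}(d)$.

Finally, there are $d^{\ell(\rho)}$ choices of $s$, and $d^{\ell(\rho)}\langle F,p_{\rho/d}\rangle=\langle F(\mathbf x^d),p_\rho\rangle$. Subtracting $S_0$ from $S_1$ gives (6.2). ∎

## §7: Chains of lattices and Macdonald polynomials

We now evaluate $Z^1/Z^0$ and finish the proof of Lemma 3.3. All identities are taken in ranks at most $n$. Write $h=a+l+1$ for the hook length and $\zeta_X$ for the zeta function of $X$.

**Proposition 7.1.** *One has*
$$\frac{Z^1}{Z^0}=\sum_\lambda u^{(1-g)(2n(\lambda)+|\lambda|)}\prod_{s\in\lambda}\zeta_X(q^au^h)\prod_{i=1}^k\widetilde H_\lambda(\mathbf x_i;qu,u^{-1}).\tag{7.1}$$

It is enough to use $\ell=\max(n,2)$ variables in each alphabet. Let $\pi:\mathcal X\to X$ be the stack of $\ell$-th roots of the $p_i$, so that $\pi^*p_i=\ell\tilde p_i$. Its canonical bundle is $\omega=\pi^*K_X\otimes\mathcal O\big((\ell-1)\sum\tilde p_i\big)$.

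A bundle $\mathcal E$ on $\mathcal X$ amounts to the bundle $\pi_*\mathcal E$ with the flags given by the subsheaves $\pi_*\mathcal E(-j\tilde p_i)$. Let $\operatorname{wt}(\mathcal E)$ be $u^{\chi(\pi_*\mathcal E)}$ times the monomial recording these flags. It is multiplicative in exact sequences. Locally, $\mathcal O(m\tilde p)$ contributes
$$y_m=u^{\lfloor m/\ell\rfloor}x_{1+(m\bmod\ell)}.\tag{7.2}$$

Let $\mathbb K$ be the local field at a point of $X$, and put $V_i=\mathbb K[\theta]/(\theta^{\lambda_i})$. A *chain of type $\lambda$* is a sequence of $\theta$-stable lattices $\Lambda_i\subset V_i$ such that $1\in\Lambda_1$ and the projection $V_i\to V_{i+1}$ maps $\Lambda_i$ into $\Lambda_{i+1}$. For residue field $\mathbb F_q$, let $f_\lambda(q,u)\in1+u\mathbb Z[[u]]$ count the chains by their total index over the standard lattices.

At a marked point, take lattices on $\mathcal X$ instead, and require that $\Lambda_i(-(\ell-1)\tilde p)$ map into $\Lambda_{i+1}$. Let $F_\lambda(x)$ be the sum of the local weights of these chains, divided by $f_\lambda(q,u)$. At $x=(1,0,\dots,0)$ only lattices pulled back from $X$ survive, so $F_\lambda(1,0,\dots,0)=1$.

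**Lemma 7.2.** *With $v$ running over all closed points of $X$,*
$$\frac{Z^1}{Z^0}=\sum_\lambda u^{(1-g)(2n(\lambda)+|\lambda|)}\prod_vf_\lambda(q^{\deg v},u^{\deg v})\prod_{i=1}^kF_\lambda(\mathbf x_i).\tag{7.3}$$

*Proof.* Work in the category $\mathcal C$ of coherent sheaves on $\mathcal X$ with a nilpotent endomorphism. Call a bundle admissible if its direct image on $X$ is. For a bundle $\mathcal G$ in $\mathcal C$, put
$$Z(\mathcal G)=\sum_{\mathcal E\ \text{admissible}}\frac{|\operatorname{Hom}_{\mathcal C}(\mathcal G,\mathcal E)|}{|\operatorname{Aut}_{\mathcal C}\mathcal E|}\operatorname{wt}(\mathcal E).$$
Then $Z^0=Z(0)$ and $Z^1=Z(\mathcal O[\theta]/\theta^n)$.

The complex $R\operatorname{Hom}_{\mathcal C}$ is the fibre of $\operatorname{ad}\theta$ acting on $R\operatorname{Hom}_{\mathcal X}$. Its Euler characteristic is therefore zero. Serre duality on $\mathcal X$ then gives
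$$\frac{|\operatorname{Ext}^1_{\mathcal C}(\mathcal E'',\mathcal E')|}{|\operatorname{Hom}_{\mathcal C}(\mathcal E'',\mathcal E')|}=|\operatorname{Ext}^2_{\mathcal C}(\mathcal E'',\mathcal E')|=|\operatorname{Hom}_{\mathcal C}(\mathcal E'\otimes\omega^{-1},\mathcal E'')|.\tag{7.4}$$

Suppose that $\mathcal G$ is admissible. Given a map $\mathcal G\to\mathcal E$, let $\mathcal E'$ be the saturation of its image and let $\mathcal E''=\mathcal E/\mathcal E'$. Then $\mathcal E'$ is admissible, and $\mathcal E$ is admissible exactly when $\mathcal E''$ is. No nontrivial automorphism of $\mathcal E'$ fixes the map from $\mathcal G$. Summing over extensions with (7.4), we get
$$Z(\mathcal G)=\sum_{\mathcal G\to\mathcal E'}\operatorname{wt}(\mathcal E')\,Z(\mathcal E'\otimes\omega^{-1}),\tag{7.5}$$
where the sum is over generically surjective maps to bundles, including $\mathcal E'=0$.

Each application of (7.5) lowers the smallest slope by at most $2g+k$, so we may iterate it $n$ times. This expresses $Z^1/Z^0$ as the sum of $\prod\operatorname{wt}(\mathcal E_i)$ over sequences of generically surjective maps
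$$\mathcal O[\theta]/\theta^n\to\mathcal E_1,\qquad\mathcal E_i\otimes\omega^{-1}\to\mathcal E_{i+1}.$$
The ranks of the $\mathcal E_i$ form a partition $\lambda$. The generic fibre of $\Lambda_i=\mathcal E_i\otimes\pi^*K_X^{\,i-1}$ is canonically $\mathbb F_q(X)[\theta]/(\theta^{\lambda_i})$. Such a sequence is thus a collection of local chains, standard at almost every point. The standard lattices and the twists by $K_X$ contribute the power of $u$ in (7.3). ∎

**Lemma 7.3.** *One has*
$$F_\lambda(x)=\widetilde H_\lambda(x;qu,u^{-1}),\qquad f_\lambda(q,u)=\prod_{s\in\lambda}(1-q^au^h)^{-1}.\tag{7.6}$$
*Thus the chains at a marked point have total weight $u^{-n(\lambda)}P_\lambda\big(x/(1-u);qu,u\big)$.*

*Proof.* We compute (7.3) in a second way for $X=\mathbb P^1$. Let $b_\lambda$ be the coefficient of $\prod_iF_\lambda(\mathbf x_i)$ in that case. We use the notation of Section 1 with parameters $(qu,u^{-1})$, so that
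$$\frac1c=\sum_{\chi\ge1}\frac{q^\chi-1}{q-1}\,u^\chi.\tag{7.7}$$

First mark the two points $0,\infty$. By the Birkhoff decomposition, every bundle on $\mathcal X$ is a sum of line bundles $L_{ij}=\mathcal O(i\tilde0+j\tilde\infty)$, with $0\le i<\ell$ and $j\in\mathbb Z$.

The number of nilpotent endomorphisms divided by the number of automorphisms can be computed modulo the radical of the endomorphism ring. Also
$$\sum_m\frac{q^{m^2-m}}{|GL_m(\mathbb F_q)|}\,s^m=\exp\sum_{d\ge1}\frac{s^d}{d(q^d-1)} .$$
Taking the product over the admissible $L_{ij}$ and using (7.7), we obtain
$$\sum_\lambda b_\lambda F_\lambda(x)F_\lambda(y)=\Pi(x,y).\tag{7.8}$$
In degree $m$, the rank of the tensor $\Pi$ is the number of partitions of $m$. So the $F_\lambda$ are symmetric and form a basis of the symmetric polynomials in each degree $m\le n$.

Next mark the point $1$ as well, with alphabet $(1,\epsilon,0,\dots)$, and take the coefficient of $\epsilon$. An object is now a sum of line bundles $L_{ij}$ together with a line in the fibre at $1$. Exactly one indecomposable summand carries the line.

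Whenever there is a nonzero map between two of the $L_{ij}$, there is one that does not vanish at $1$, and it can be used to remove a coordinate of the line. So the indecomposables carrying the line correspond to the finite nonempty sets of $L_{ij}$ with no nonzero maps between distinct members. Each has only scalar endomorphisms. These sets are described by
$$0\le i_1<\dots<i_m<\ell,\qquad j_1>\dots>j_m>j_1-\ell .$$
There is exactly one for each choice of the $i$'s, of the set of residues of the $j$'s modulo $\ell$, and of $\chi\in\mathbb Z$. The degrees $\lfloor j_s/\ell\rfloor$ differ by at most one, so $h^0=\max(\chi,0)$.

Let $\beta_\lambda$ be the coefficient of $\epsilon$ in $F_\lambda(1,\epsilon,0,\dots)$. By (7.7),
$$\sum_\lambda b_\lambda\beta_\lambda F_\lambda(x)F_\lambda(y)=\frac1c\,\Pi(x,y)\sum_{m\ge1}e_m(x)e_m(y).\tag{7.9}$$
Comparing (7.8) and (7.9) with (1.3) gives $\mathsf DF_\lambda=(1+c\beta_\lambda)F_\lambda$. The spectrum of $\mathsf D$ is simple and the normalizations agree. Hence $F_\lambda=\widetilde H_{\bar\lambda}$ for some partition $\bar\lambda$.

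To identify $\bar\lambda$, filter each $V_i$ by powers of $\theta$. The graded pieces of $\Lambda_i$ have the form $\mathcal O(m_{ij}\tilde p)\,\theta^{j-1}$. The chain conditions imply that the numbers $m_{ij}+(i-1)\ell$ form a semistandard tableau of shape $\lambda$ with nonnegative entries. Every such tableau arises from a split chain. By (7.2), the weight of the chain is $u^{-n(\lambda)}\prod y_m$, the product being over the entries $m$ of the tableau.

Thus the lowest term of $F_\lambda$ in $u$ has leading monomial $x^\lambda$. By (1.1), the lowest term of $\widetilde H_{\bar\lambda}$ is $u^{-n(\bar\lambda)}s_{\bar\lambda}$. So $\bar\lambda=\lambda$.

Now (1.2) and (7.8) determine $b_\lambda$. Put $g_\lambda=f_\lambda\prod_s(1-q^au^h)$. The result is
$$\prod_{v\in\mathbb P^1}g_\lambda(q^{\deg v},u^{\deg v})=1,$$
and this holds over every finite extension of $\mathbb F_q$. Suppose that $m>0$ is the least exponent with a nonzero coefficient in $g_\lambda(q',u)$ for some power $q'$ of $q$. The coefficient of $u^m$ in the product over $\mathbb F_{q'}$ is $q'+1$ times that coefficient, a contradiction. Hence $g_\lambda=1$. ∎

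Proposition 7.1 follows from these two lemmas.

*Proof of Lemma 3.3.* Enlarge the number field so that its Galois group acts trivially on $H^*(X,\mathbb Z/3)$. By Hilbert irreducibility, choose a generic $\xi$ whose entries are permuted by the Galois group through all of $\mathfrak S_n^k$. The varieties $Y_m$ and the operator $L^+$ are defined over the number field. Proposition 2.1 and Theorem 5.1 give a Galois-equivariant identification $H^*(Y_m)=\mathcal R_{\le m}$ with $3$-adic coefficients.

Fix $m$. By Chebotarev's theorem, choose a large prime of good reduction whose Frobenius permutes $\xi$ by $\sigma$. Let $q$ be its norm, and let $\alpha_1,\dots,\alpha_{2g}$ be the Frobenius eigenvalues on $H^1(X)$. The group $\Gamma$ generated by $q$ and the $\alpha_i$ is torsion-free, since its generators are congruent to $1$ modulo $3$.

On tautological classes, Frobenius acts as $\sigma^{\pm1}\mathsf F$, where
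$$\mathsf F\eta_{ij}=q\,\eta_{ij},\qquad\mathsf F\tau_j(\gamma)=q^{j-1}\tau_j(\operatorname{Frob}\gamma).$$
The operator $\mathsf F$ commutes with $\sigma$ and preserves $\mathcal I$. Its eigenvalues in degree $j$ lie in $\Gamma$ and have absolute value $q^{j/2}$.

Apply the trace formula to $Y_m$ over $\mathbb F_{q^\nu}$, for all $\nu\equiv1$ modulo the order of $\sigma$, and compare with Propositions 6.1 and 7.1. Both expressions are fixed linear combinations of $\nu$-th powers of elements of $\Gamma$. As $\Gamma$ is torsion-free, their coefficients agree. We may therefore replace every $\alpha_i$ by $q^{1/2}$ and treat $q^{1/2}$ as an indeterminate.

With $z^2=qu$, $w^2=u^{-1}$ and $zw=q^{1/2}$, the series (7.1) then becomes $\Omega_{g,k,0}$. Since $Y_m$ is smooth of dimension $\kappa+m$, we obtain
$$\sum_{j,m}u^mq^{\kappa+m}(-q^{-1/2})^j\operatorname{Tr}(\sigma\mid\mathcal R^j_{\le m})=\operatorname{sgn}(\sigma)\,q^\kappa u^{\kappa-1}\langle\operatorname{Log}\Omega_{g,k,0},p_\rho\rangle .$$
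Multiplication by $q^{-\kappa}(1-z^2)$ gives (3.2). ∎

Theorem 3.1 is now proved.

## §8: The wild $P=W$ theorem

As an application, we compare the weight filtration with the perverse filtration. Throughout this section all $\mu^i=(1^n)$.

Fix $X$ and irregular types with regular semisimple leading terms. We use the correspondence of Biquard and Boalch [BB] in the following form.

The variety $M$ is diffeomorphic to the moduli space $M_\xi$ of $\alpha$-stable parabolic Higgs bundles with polar parts $\xi$. The higher order terms of $\xi$ are determined by the irregular types. Its residues are a fixed multiple of $\log|a_{ij}|$, and the weights $\alpha$ are determined by $\arg a_{ij}$. Both spaces parametrize solutions of Hitchin's equations on one Hermitian bundle, asymptotic to fixed diagonal models, modulo gauge transformations with diagonal limits. In particular, the universal connection and the universal Higgs bundle have the same underlying topological bundle and the same graded lines at the $p_i$, up to elementary modifications along those lines.

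Let $\mathsf h:M_\xi\to A$ be the Hitchin map. Write $R\mathsf h_*\mathbb Q\cong\bigoplus_i\mathcal P_i[-i]$, with $\mathcal P_i[\kappa]$ perverse. The subspace $P_m$ is the contribution of the summands with $i\le m$.

**Theorem 8.1.** *Under this diffeomorphism, $P_mH^*(M_\xi)=W_{2m}H^*(M)=W_{2m+1}H^*(M)$.*

*Proof.* *Step 1. Tautological classes.*

By Proposition 2.2 and Lemma 3.2, $H^*(\mathcal M)$ is generated by the tautological classes of the bundle coming from $\mathcal B(a^+)$, and $W_{2m}$ is its part of level at most $m$.

This bundle agrees with that of the irregular connection outside discs around the poles. Inside a disc, both depend only on the local Stokes data, and they do so $T$-equivariantly. The space of local Stokes data is equivariantly contractible. Gluing the two extensions to form a bundle on a sphere shows that their classes $\tau_j(1)$ differ by polynomials of degree $j-1$ in the $\eta$'s, while the other generators agree. Elementary modifications have the same effect.

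Hence the cohomology of the Higgs stack is tautologically generated, and its level filtration corresponds to $W$. Reducing modulo $\eta_{11}$ gives the weight filtration on $H^*(M)$.

*Step 2. Generic residues.*

Suppose that the residues satisfy the conditions of Section 5. Then Theorem 5.1 applies, and gives
$$\dim H^*(Y_m)=\sum_{i\le m}\dim W_{2i}H^*(M).$$
Let $\pi_m:Y_m\to A$ be the projection. For a family of integral planar curves with smooth relative Hilbert schemes, [MY] and [MiS] show that the $\mathcal P_i$ are the intermediate extensions of the exterior powers of $H^1$ of the smooth curves, and that
$$R\pi_{m*}\mathbb Q\cong\bigoplus_{i+j\le m}\mathcal P_i[-i-2j].\tag{8.1}$$
Thus $\dim H^*(Y_m)=\sum_{i\le m}\dim P_i$, and so $\dim P_m=\dim W_{2m}$.

Let $\pi_m^\circ$ be the restriction of $\pi_m$ to $Y_m^\circ=Y_m\setminus\iota Y_{m-1}$. Consider the Gysin triangle
$$R\pi_{m-1*}\mathbb Q[-2]\to R\pi_{m*}\mathbb Q\to R\pi^\circ_{m*}\mathbb Q .$$
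For a smooth curve, the first map is injective on cohomology, with cokernel $\bigoplus_{i\le m}\wedge^iH^1[-i]$. By (8.1), all perverse constituents of the first two terms have full support. So the perverse constituents of the third term are the $\mathcal P_i[-i]$ with $i\le m$.

The correspondence defining $L^+$ restricts to these open sets, because $c_{11}\notin Z'$ implies $c_{11}\notin Z$ when $Z\subset Z'$. For large $N$, the variety $Y_N^\circ$ is an affine bundle over $M_\xi$, on which $\eta_{11}$ vanishes. We obtain a morphism
$$(L^+)^{N-m}:R\pi_{m*}^\circ\mathbb Q\to R\pi^\circ_{N*}\mathbb Q=R\mathsf h_*\mathbb Q,$$
whose image in cohomology lies in $P_m$. By Theorem 5.1 and Step 1, this image contains $W_{2m}$. The dimensions agree, so $P_m=W_{2m}$.

*Step 3. Arbitrary residues.*

Since $a$ is generic, a small perturbation of $\alpha$ does not change $M_\xi$. Choose $\alpha$ generic, and let the residues vary subject to having sum zero. This gives a smooth family $\mathfrak M$ over the space of residues, with a proper Hitchin map.

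Residues of the form prescribed by the correspondence are Zariski dense. So we can choose a general fibre $M_{\xi'}$ to which Step 2 applies. By Step 1, $H^*(\mathfrak M)$ surjects onto both $H^*(M_\xi)$ and $H^*(M_{\xi'})$. By Theorem 3.1, these two spaces have the same dimension.

A cycle in $M_\xi$ can be moved to nearby fibres, since the family is smooth. Hence the kernel of restriction to $M_{\xi'}$ is contained in the kernel of restriction to $M_\xi$, and the two kernels coincide. The resulting isomorphism between the cohomology rings preserves tautological classes.

It also preserves the perverse filtrations. Indeed, the perverse summands of the Hitchin direct image on the total family are locally acyclic over the space of residues. Up to a common shift, they therefore remain perverse on each fibre. So $P_m$ on either fibre is the image of $P_mH^*(\mathfrak M)$. The theorem for $\xi$ now follows from the theorem for $\xi'$. ∎
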